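\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathptmx}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\form}{\mathfrak{a}}
\newcommand{\Lt}{\mathsf{L}_2}
\newcommand{\Hs}{\mathsf{H}}
\newcommand{\Ho}{\mathsf{H}^1_0}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{_\eps}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\dist}{dist}
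\DeclareMathOperator{\capty}{cap}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\parskip=2mm
\parindent=0mm

\title{Anderson localization for the random crushed ice problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 82B44; Secondary 35B27, 47B80, 60K37}

\begin{abstract}
Let $\A\e$ be the Dirichlet Laplacian in the complement of a Poisson
cloud of identical star-shaped holes, for instance balls, with intensity
$\eps^{-n}$ in $\R^n$, $n\ge2$. We prove that, for every size and
intensity of the holes, the spectrum near zero is almost surely pure
point with exponentially decaying eigenfunctions, and that strong
dynamical localization holds there. Such results were known for bounded
Poisson potentials. If the holes are tiny and their capacity per unit
volume $q\e$ has a positive finite limit, we obtain localization in the
whole interval $[0,q\e-\delta\e)$, that is, up to the edge of the
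homogenized operator. Apart from a logarithmic factor, $\delta\e$ is the
volume fraction of the holes for $n\ge3$ and $\eps^2$ for $n=2$. The
proof extends the form estimates of Khrabustovskyi and Post to random
holes and very large cubes, and combines them with a multiscale analysis
that needs no unique continuation.

\bigskip
\noindent\emph{Keywords:} crushed ice problem; hard Poisson obstacles;
Anderson localization; homogenization; capacity
\end{abstract}

\maketitle

\section{Introduction}

This paper is about a quantum particle moving among randomly placed
impenetrable obstacles. The model is called the \emph{quantum Lorentz
gas}, the \emph{Kac--Luttinger model}~\cite{KL73} or, when the obstacles
are tiny, the \emph{random crushed ice problem}. We begin with its
description and with the question to be answered.

Let $\omega$ be a Poisson process of intensity $\eps^{-n}$ in $\R^n$,
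$n\ge2$, and let $D\e$ be a compact set. We consider the Dirichlet
Laplacian $\A\e\ge0$ in
\begin{equation}\label{domain}
 \Omega\e:=\R^n\setminus\bigcup_{y\in\omega}(y+D\e).
\end{equation}
Suppose that $q\e:=\capty(D\e)\eps^{-n}$ tends to $q\in(0,\infty)$. Then
in every fixed bounded region the holes act asymptotically as the
constant potential $q$. Results of this kind go back to V.A.~Marchenko and
E.Ya.~Khruslov~\cite{MK64}, M.~Kac~\cite{K74}, J.~Rauch and
M.~Taylor~\cite{RT75}, and D.~Cioranescu and F.~Murat~\cite{CM82}. For
\emph{periodic} holes, A.~Khrabustovskyi and O.~Post~\cite{KP18} estimated
the difference of the resolvents in operator norm, in unbounded domains
as well. In particular, the periodic operator has no spectrum below
$q-o(1)$.

The random operator behaves differently. Almost surely $\Omega\e$
contains arbitrarily large balls, so $\sigma(\A\e)=[0,\infty)$ for each
$\eps$. What is the nature of the spectrum in $[0,q)$, which
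homogenization does not see?

One expects it to consist of eigenvalues whose eigenfunctions are trapped
in regions with too few holes. The main evidence, the Lifshitz tail of the
density of states, was obtained by M.D.~Donsker and
S.R.S.~Varadhan~\cite{DV75}; see~\cite{S98} for later developments.
Localization itself was proved by F.~Germinet, P.D.~Hislop and
A.~Klein~\cite{GHK07} for \emph{soft} obstacles, that is, for
$-\Delta+\sum_{y\in\omega}W(\cdot-y)$ with bounded, compactly supported
$W\ge0$. Their proof uses the quantitative unique continuation principle
of J.~Bourgain and C.~Kenig~\cite{BK05}, whose constants depend on the
supremum of the potential. Hard obstacles can seal off a region completely
or almost completely, and no such principle holds for them. To our
knowledge, localization for~\eqref{domain} has remained open in every
dimension $n\ge2$, even for balls, whenever $\Omega\e$ has an unbounded
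component.

We prove exponential and dynamical localization near zero for all sizes
and intensities of the holes (Theorem~\ref{thm:1}). In the crushed ice
regime we show that it extends up to $q\e-\delta\e$ with an explicit
$\delta\e\to0$ (Theorem~\ref{thm:2}). For balls of radius $r$ and
intensity $\nu$ in $\R^3$, with $\nu r^3$ small, the interval of
localization contains all energies
\begin{equation}\label{physical}
 0\le E<4\pi r\nu\,\bigl(1-\nu r^3\,|\ln(\nu r^3)|^{20}\bigr).
\end{equation}

The proof of Theorem~\ref{thm:2} is built on the main idea
of~\cite{KP18}. A smooth function is made to vanish on the holes by means
of cut-off capacitary potentials. The two quadratic forms are then
compared with this function in one argument and an \emph{arbitrary}
finite energy function in the other, and the capacity appears through an
integration by parts. In~\cite{KP18} the potentials are cut off at a
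distance of order $\eps$, and for $n=3$ the error is $\mathcal O(\eps)$.
We cut them off at a very large distance, almost $\eps^{-3}$ for $n=3$,
and combine them in a product. The resulting error term has mean exactly
zero, which leads to the precision $\eps^6$ up to logarithms.

The following works are related to our results or supply parts of the
method.
\begin{itemize}
\item For Schr\"odinger operators with a weak random potential $\lambda V$,
localization below the averaged spectral edge was studied by
F.~Klopp~\cite{Kl02}. On $\Z^3$, A.~Elgart~\cite{E09} came within
$\lambda^{4-o(1)}$ of the renormalized edge. Theorem~\ref{thm:2} is the
analogue for hard obstacles, with $\eps^3$ in the role of $\lambda^2$.
The recent lattice version~\cite{LLZ26} of the Bourgain--Kenig theorem
also concerns bounded potentials.

\item A.-S.~Sznitman~\cite{S23} used small dilations of the Poisson cloud
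to show that the principal eigenvalue among hard balls is not too
concentrated. We borrow this device, apply it to the eigenvalue counting
function and average over the size of the cube. This replaces unique
continuation.

\item Multiscale analysis is due to J.~Fr\"ohlich and
T.~Spencer~\cite{FS83}. We adapt the scheme of~\cite{DK89} and the passage
to dynamical localization from~\cite{DS01,GK01}. Since our bound on
resonances holds only on average over cubes, we give the argument in full.

\item Products of scattering solutions are the classical Jastrow
factors~\cite{J55}. Their role here resembles that of the exponential
transform for white noise potentials in~\cite{HL15}.

\item For fluctuations of the crushed ice eigenvalues in a \emph{fixed}
bounded domain see~\cite{FOT85} and the recent preprint~\cite{BF26}.
\end{itemize}

\section{Setting of the problem and main results}

Let $n\ge2$, and let $B_r$ be the open ball of radius $r$ centered at $0$.
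We fix a set $D\subset\overline{B_1}$ which is the closure of a smooth
domain containing $0$, and we assume that it is star-shaped:
\begin{equation}\label{star}
 D\subset\tau D\qquad\text{for all }\tau\ge1 .
\end{equation}
The holes are the translates of $D\e:=d\e D$, where $d\e>0$. They may
overlap. With $\Omega\e$ given by~\eqref{domain}, $\A\e$ is the
self-adjoint operator in $\Lt(\Omega\e)$ associated with the form
$\int|\nabla u|^2\dd x$ on $\Ho(\Omega\e)$. Functions are always extended
by zero to the holes. The symbol $\|\cdot\|$ denotes the $\Lt$-norm or the
corresponding operator norm, and $\|\cdot\|_O$ is the norm of $\Lt(O)$.
For the measurability in $\omega$ of the semi-group and of the Dirichlet
eigenvalues we refer to~\cite{S98,S23}.

\begin{definition}\label{def:loc}
The operator $\A\e$ is \emph{localized in $[0,E_0)$ with rate $\alpha>0$}
if the following holds.
\begin{itemize}
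\item[(i)] Almost surely its spectrum in $[0,E_0)$ is pure point, and each
eigenfunction $\psi$ with eigenvalue in $[0,E_0)$ satisfies
$e^{\alpha|x|}\psi\in\Lt(\R^n)$.
\item[(ii)] For every ball $B$ and every $p>0$,
\[
 \EE\,\sup_{t\in\R}\bigl\|\,|x|^p\,e^{-it\A\e}\,
 \one_{[0,E_0)}(\A\e)\,\one_B\bigr\|^2<\infty .
\]
\end{itemize}
\end{definition}

Since $\sigma(\A\e)=[0,\infty)$, the eigenvalues in (i) are dense in
$[0,E_0)$. Our first result involves no small parameter.

\begin{theorem}\label{thm:1}
For all $\eps>0$ and $d\e>0$ there are $E_0,\alpha>0$ such that $\A\e$ is
localized in $[0,E_0)$ with rate $\alpha$.
\end{theorem}

We turn to tiny holes. For an open set $O\supset D\e$, let $\capty(D\e,O)$
be the infimum of $\|\nabla u\|^2$ over all $u\in\mathsf C_0^\infty(O)$
equal to $1$ near $D\e$. We put $\capty(D\e):=\capty(D\e,\R^n)$ for
$n\ge3$ and $\capty(D\e):=\capty(D\e,B_1)$ for $n=2$, and assume that
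\begin{equation}\label{q}
 q\e:=\capty(D\e)\,\eps^{-n}\to q\in(0,\infty)\qquad\text{as }\eps\to0 .
\end{equation}
Then $d\e$ is of order $\eps^{n/(n-2)}$ for $n\ge3$, and $|\ln d\e|$ is
of order $\eps^{-2}$ for $n=2$.

\begin{theorem}\label{thm:2}
Let \eqref{q} hold, and set
\begin{equation}\label{delta}
 \delta\e:=|\ln\eps|^{20}\cdot
 \begin{cases}\eps^2,&n=2,\\ \eps^{2n/(n-2)},&n\ge3.\end{cases}
\end{equation}
If $\eps$ is small enough, then for every $E_0\in(0,q\e-\delta\e]$ the
operator $\A\e$ is localized in $[0,E_0)$ with rate
$\alpha=\frac1{60}\sqrt{(q\e-E_0)/n}$.
\end{theorem}

Taking $n=3$, $D=\overline{B_1}$, $d\e=\eps^3$ and rescaling, one
obtains~\eqref{physical}.

\begin{remark}
Heuristically, the fluctuations of the cloud act as a white noise
potential of variance $\eps^n$. For $n=2,3$ its natural energy scale is
$\eps^{2n/(4-n)}$, which is the power in~\eqref{delta}. For $n=3$ extended
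states are expected beyond this distance above $q\e$, up to logarithms.
We prove nothing about the spectral type above $q\e-\delta\e$, and we have
not optimized the exponent $20$. Assumption~\eqref{star} is needed only
for Lemma~\ref{lem:wegner}.
\end{remark}

Both theorems will be deduced from the criterion established in the next
section.

\section{Multiscale framework}

In this section the hole is a fixed compact set $K\subset\overline{B_1}$
with $K\subset\tau K$ for $\tau\ge1$, and $\omega$ has an arbitrary
intensity $\nu>0$. We write $\Omega=\Omega(\omega)$ for the perforated set
and $\A$ for its Dirichlet Laplacian. Let $\Lambda_r(z):=z+(-r,r)^n$ and
$\Lambda_r:=\Lambda_r(0)$. For a cube $\Lambda$ we denote by $\A(\Lambda)$
the Dirichlet Laplacian in $\Omega\cap\Lambda$ and by $\lambda(\Lambda)$
its lowest eigenvalue ($+\infty$ if $\Omega\cap\Lambda=\varnothing$). We
fix $E_1\ge1$. All constants in this section depend only on $n$ and $E_1$.

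\begin{theorem}\label{thm:crit}
There are $C_*,p_*>0$ with the following property. If $0<E_0\le E_1$,
$\delta>0$ and $L\ge1$ satisfy
\begin{equation}\label{crit}
 \sqrt\delta\,L\ge C_*\ln(2+\nu+L),\qquad
 \PP\bigl(\lambda(\Lambda_{3L})<E_0+\delta\bigr)\le p_*,
\end{equation}
then $\A$ is localized in $[0,E_0)$ with rate $\frac1{40}\sqrt{\delta/n}$.
\end{theorem}

Some sets of configurations below are defined by the existence of an
energy with a certain property. For these, $\PP$ means outer probability.
It is subadditive, and it is submultiplicative on sets determined by the
points of $\omega$ in disjoint regions.

\subsection{Estimates for resonances}

We start with a Wegner estimate averaged over the size of the cube.

\begin{lemma}\label{lem:wegner}
For $r\ge1$ and every bounded interval $I\subset(-\infty,E_1+3]$,
\[
 \int_{r+1}^{r+2}\EE\,\tr\one_I\bigl(\A(\Lambda_s)\bigr)\dd s
 \le C(1+\nu)\,r^{2n+1}|I| .
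\]
\end{lemma}

\begin{proof}
Let $N(s,E,\omega)$ be the number of eigenvalues of $\A(\Lambda_s)$ not
exceeding $E$, and let $\mathcal N(s,E)$ be its expectation. Comparison
with the cube without holes gives
\begin{equation}\label{count}
 N(s,E,\omega)\le(s\sqrt E)^n,\qquad E\ge0 .
\end{equation}
Let $E>0$ and $1\le\tau\le2$. As $K\subset\tau K$, we have
$\tau(\Omega(\omega)\cap\Lambda_s)\subset\Omega(\tau\omega)\cap\Lambda_{\tau s}$.
Hence, by the min-max principle,
\[
 N(s,\tau^2E,\omega)\le N(\tau s,E,\tau\omega).
\]
The process $\tau\omega$ has intensity $\tau^{-n}\nu$. Adding an
independent Poisson process of intensity
$(1-\tau^{-n})\nu\le n(\tau-1)\nu$ restores the law of $\omega$. This does
not change the right-hand side unless a new point falls into
$\Lambda_{\tau s+1}$. By~\eqref{count},
\[
 \mathcal N(s,\tau^2E)\le\mathcal N(\tau s,E)
 +n(\tau-1)\nu\,(2\tau s+2)^n(\tau s\sqrt E)^n .
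\]
Put $F(E):=\int_{r+1}^{r+2}\mathcal N(s,E)\,s^{-1}\dd s$. The measure
$s^{-1}\dd s$ is invariant under dilations, so
\[
 \int_{r+1}^{r+2}\mathcal N(\tau s,E)\frac{\dd s}s-F(E)
 \le\int_{r+2}^{\tau(r+2)}\mathcal N(s,E)\frac{\dd s}s
 \le(\tau-1)(6r\sqrt E)^n .
\]
Together these inequalities give
\[
 0\le F(\tau^2E)-F(E)\le C(1+\nu)r^{2n}E^{n/2-1}(\tau^2E-E).
\]
Moreover, $F(E)=0$ for $E<(r+2)^{-2}$. Since $n\ge2$, the function $F$ is
Lipschitz on $(-\infty,E_1+3]$ with constant $C(1+\nu)r^{2n}$. The lemma
follows because $s\le3r$.
\end{proof}

We call $\Lambda_r(z)$ \emph{$(E,\eta)$-resonant} if
$\dist\bigl(E,\sigma(\A(\Lambda_s(z)))\bigr)\le\eta$ for \emph{all}
$s\in[r+1,r+2]$.

\begin{corollary}\label{cor:pair}
Let $r,r'\in[1,\rho]$ and $0<\eta\le1$, and let $\Lambda_{r+3}(z)$ and
$\Lambda_{r'+3}(z')$ be disjoint. The probability that, for some
$E\in[0,E_1]$, both $\Lambda_r(z)$ and $\Lambda_{r'}(z')$ are
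$(E,\eta)$-resonant is at most $C(1+\nu)\rho^{3n+1}\eta$.
\end{corollary}

\begin{proof}
Let $X(s,s')$ count the pairs consisting of an eigenvalue
$\lambda\le E_1+1$ of $\A(\Lambda_s(z))$ and an eigenvalue of
$\A(\Lambda_{s'}(z'))$ in $[\lambda-2\eta,\lambda+2\eta]$. If both cubes
are resonant, the integral of $X$ over $[r+1,r+2]\times[r'+1,r'+2]$ is at
least $1$. The two families of operators are independent. We bound the
expectation of this integral by applying Lemma~\ref{lem:wegner} to the
second family and then~\eqref{count} to the first.
\end{proof}

Let $\Lambda$ be a cube. A real function $u\in\Hs^1(\Lambda)$ is an
\emph{$E$-solution in $\Lambda$} if $-\Delta u=Eu$ weakly in
$\Omega\cap\Lambda$ and $\phi u\in\Ho(\Omega\cap\Lambda)$ for each Lipschitz
function $\phi$ with compact support in $\Lambda$. This property passes to
smaller cubes. Real eigenfunctions of $\A$, and of $\A(\Lambda')$ with
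$\Lambda'\supset\Lambda$, are solutions in $\Lambda$. Testing the equation
with $\phi^2u$ gives
\begin{equation}\label{ims}
 \|\nabla(\phi u)\|^2-E\|\phi u\|^2=\|u\nabla\phi\|^2 .
\end{equation}

\begin{lemma}\label{lem:nonres}
Let $E\in[0,E_1]$ and $r\ge1$. If $\Lambda_r(z)$ is not
$(E,\eta)$-resonant, then each $E$-solution $u$ in $\Lambda_{r+2}(z)$
satisfies
\[
 \|u\|_{\Lambda_r(z)}\le C_1\eta^{-1}\|u\|_{\Lambda_{r+1}(z)\setminus\Lambda_r(z)} .
\]
\end{lemma}

\begin{proof}
We may take $z=0$. Choose $s\in[r+1,r+2]$ with
$\dist(E,\sigma(\A(\Lambda_s)))>\eta$. Let $\phi$ be a smooth function
equal to $1$ on $\Lambda_{r+1/3}$, supported in $\Lambda_{r+2/3}$, with
first and second derivatives bounded by $C$. Then $\phi u$ lies in the
domain of $\A(\Lambda_s)$ and
$(\A(\Lambda_s)-E)(\phi u)=-2\nabla\phi\cdot\nabla u-u\Delta\phi$. We bound
$\nabla u$ on the support of $\nabla\phi$ by applying~\eqref{ims} to a
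cut-off function supported in $\Lambda_{r+1}\setminus\Lambda_r$. This gives
$\eta\|\phi u\|\le C_1\|u\|_{\Lambda_{r+1}\setminus\Lambda_r}$.
\end{proof}

\subsection{Induction over the scales}

Assume~\eqref{crit}. We define
\[
 Y_k:=3^{k+5},\quad L_0:=L,\quad L_{k+1}:=Y_kL_k,\quad
 \gamma_0:=\tfrac14\sqrt\delta\,L,\quad\gamma_{k+1}:=(Y_k-33)\gamma_k .
\]
Since $\sum_k33/Y_k<1/2$, one has
\begin{equation}\label{scales}
 \gamma_k\ge\tfrac18\sqrt\delta\,L_k,\qquad \gamma_k\ge4^k\gamma_0,\qquad
 L_{k+1}\le Le^{C(k+1)^2}.
\end{equation}
The points $z\in2L_k\Z^n$ are called \emph{$k$-sites}, and
$\Lambda_{L_k}(z)$ is the \emph{cell} of $z$. As $Y_k$ is odd, the cell of
a $k$-site lies in the cell of exactly one $(k+1)$-site. Two $k$-sites are
\emph{separated} if $|z-z'|_\infty\ge8L_k$. A $k$-site $z$ is
\emph{$E$-good} if every $E$-solution in $\Lambda_{3L_k}(z)$ satisfies
\begin{equation}\label{good}
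 \|u\|_{\Lambda_{L_k}(z)}\le e^{-\gamma_k}\max_{z'}\|u\|_{\Lambda_{L_k}(z')},
\end{equation}
where $z'$ runs over the $3^n$ $k$-sites with $|z-z'|_\infty\le2L_k$.
Otherwise it is \emph{$E$-bad}. This depends only on
$\omega\cap\Lambda_{3L_k+1}(z)$, and for separated sites these regions are
disjoint.

Let $p_k$ be the supremum, over all pairs of separated $k$-sites, of the
probability that both are $E$-bad for some common $E\in[0,E_0]$. We put
\[
 P_k:=\tfrac14(9Y_k)^{-4n}\exp(-2^k),\qquad p_*:=P_0 .
\]

\begin{lemma}\label{lem:msa}
If $C_*$ is large enough, then $p_k\le P_k$ for all $k\ge0$.
\end{lemma}

\begin{proof}
\emph{The initial scale.} Suppose that $\lambda(\Lambda_{3L})\ge E_0+\delta$,
and let $u$ be an $E$-solution in $\Lambda_{3L}$ with $E\le E_0$. Take
\[
 \phi(x):=\exp\bigl(\tfrac12\sqrt\delta\,\min\{L,(2L-|x|_\infty)_+\}\bigr)-1 .
\]
Then $|\nabla\phi|\le\frac12\sqrt\delta\,(\phi+1)$, while~\eqref{ims} gives
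$\sqrt\delta\,\|\phi u\|\le\|u\nabla\phi\|$. Hence
$\|\phi u\|\le\|u\|_{\Lambda_{3L}}$. On $\Lambda_L$ we have
$\phi=e^{2\gamma_0}-1\ge3^{n/2}e^{\gamma_0}$, so the site $0$ is $E$-good.
By translation invariance, $p_0\le p_*$.

\emph{The deterministic step.} Write $Y=Y_k$, $\gamma=\gamma_k$, and put
\[
 \eta_k:=C_1(3Y)^{n/2}e^{-\gamma/2},\qquad j_0:=(Y-1)/2,\qquad j_1:=j_0+Y .
\]
For large $C_*$ we have $\eta_k\le1$. Fix a $(k+1)$-site $z$. Its $j$-th
\emph{layer} consists of the $k$-sites $z'$ with $|z'-z|_\infty=2jL_k$. We
claim that $z$ is $E$-good if
\begin{itemize}
\item[(a)] the layers $j_0<j<j_1$ contain no four pairwise separated
$E$-bad $k$-sites, and
\item[(b)] none of the cubes $\Lambda_{(2j+1)L_k}(z)$, $j_0\le j<j_1$, is
$(E,\eta_k)$-resonant.
\end{itemize}
Let $u$ be an $E$-solution in
$\Lambda_{3L_{k+1}}(z)=\Lambda_{(2j_1+1)L_k}(z)$, and let $X_j$ be the
largest norm of $u$ on a cell of the $j$-th layer. By (b) and
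Lemma~\ref{lem:nonres},
\begin{equation}\label{cross}
 X_j\le\|u\|_{\Lambda_{(2j+1)L_k}(z)}\le e^{\gamma/2}X_{j+1},
 \qquad j_0\le j<j_1 .
\end{equation}
If a layer $j_0<j<j_1$ has no bad site, then
$X_j\le e^{-\gamma}\max\{X_{j-1},X_j,X_{j+1}\}$. Since
$X_{j-1}\le e^{\gamma/2}X_j$, this forces $X_j\le e^{-\gamma}X_{j+1}$.
By (a), a maximal separated family of bad sites has at most three
elements, and each bad site is within three lattice steps of one of them.
Thus at most $21$ of these $Y-1$ layers contain a bad site. We
use~\eqref{cross} for those layers and for $j=j_0$, and get
\[
 \|u\|_{\Lambda_{L_{k+1}}(z)}\le e^{11\gamma}e^{-(Y-22)\gamma}X_{j_1}
 =e^{-\gamma_{k+1}}X_{j_1}.
\]
This proves the claim.

\emph{The probabilistic step.} If two separated $(k+1)$-sites are both
$E$-bad, then (a) fails for one of them or (b) fails for both. Four
separated $k$-sites form two independent pairs. Hence, by
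Corollary~\ref{cor:pair} and~\eqref{scales},
\begin{align*}
 p_{k+1}&\le2(3Y_k)^{4n}p_k^2+CY_k^2(1+\nu)L_{k+1}^{3n+1}\eta_k\\
 &\le2(3Y_k)^{4n}p_k^2
 +\bigl[(1+\nu)L^{3n+1}e^{-\gamma_0/4}\bigr]
 \exp\bigl(C(k+1)^2-4^{k-1}\gamma_0\bigr).
\end{align*}
If $p_k\le P_k$, the first term is at most $P_{k+1}/2$. For large $C_*$ the
square bracket is at most $1$, and the last factor is at most $P_{k+1}/2$
for all $k$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:crit}}

Let $\one_x$ be the indicator function of the cell of a $0$-site $x$.
Consider $0$-sites with $10L_k\le|x-y|_\infty<10L_{k+1}$. Their cells lie
in the cells of two separated $k$-sites $x',y'$. Outside a set of
probability $P_k$, for every $E\in[0,E_0]$ one of $x',y'$ is $E$-good. Fix
such a configuration.

Let $\rho$ be large, and let $\psi_j$ be the real orthonormal
eigenfunctions of $\A(\Lambda_\rho)$ with eigenvalues in $[0,E_0]$. The
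Dirichlet heat kernel is dominated by the free one, so
$\sum_j\psi_j^2\le e^{E_0}(4\pi)^{-n/2}$ pointwise. For continuous $F$
supported in $(-1,E_0)$ with $|F|\le1$, we obtain from~\eqref{good}
\begin{equation}\label{corr}
 \|\one_xF(\A(\Lambda_\rho))\one_y\|
 \le e^{-\gamma_k}\sum_j\|\psi_j\|_{\Lambda_{3L_k}(x')}\|\psi_j\|_{\Lambda_{3L_k}(y')}
 \le CL_k^ne^{-\gamma_k}.
\end{equation}
The spaces $\Ho(\Omega\cap\Lambda_\rho)$ increase to a dense subspace of
$\Ho(\Omega)$. Therefore the resolvents, extended by zero, converge
strongly, and $F(\A(\Lambda_\rho))\to F(\A)$ strongly. So~\eqref{corr} holds
for $F(\A)$. By bounded pointwise approximation it also holds for
$F(\lambda)=e^{-it\lambda}\one_{[0,E_0)}(\lambda)$. Consequently
\[
 \EE\,\sup_t\|\one_xe^{-it\A}\one_{[0,E_0)}(\A)\one_y\|^2
 \le P_k+CL_k^ne^{-\gamma_k}.
\]
By~\eqref{scales} the right-hand side decays faster than any power of
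$|x-y|$. Summing over $x$ we get property (ii) of Definition~\ref{def:loc}.

By (ii) and Rellich's theorem, almost surely the orbit
$\{e^{-it\A}\one_{[0,E_0)}(\A)f\}_{t\in\R}$ is relatively compact for every
compactly supported $f\in\Lt(\Omega)$. A vector with a relatively compact
orbit belongs to the pure point subspace. Hence the spectrum in $[0,E_0)$
is pure point.

It remains to prove the decay. We have $\sum_kY_k^nP_k<\infty$. By the
Borel--Cantelli lemma, almost surely for all large $k$ and all
$E\in[0,E_0]$, either the $k$-site $0$ is $E$-good, or all $k$-sites $z$
with $8L_k\le|z|_\infty\le100L_{k+1}$ are $E$-good. Let $\psi$ be a real
normalized eigenfunction with eigenvalue $E<E_0$. The first alternative
gives $\|\psi\|_{\Lambda_{L_k}}\le e^{-\gamma_k}$, which is false for large
$k$. So the second one holds. If $40L_k\le|x|_\infty<40L_{k+1}$, we can
iterate~\eqref{good} $\lceil|x|_\infty/(4L_k)\rceil$ times, starting from
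the cell containing $x$. Thus, for all large $|x|$,
\[
 \|\one_x\psi\|\le\exp\bigl(-\gamma_k|x|_\infty/(4L_k)\bigr)
 \le\exp\bigl(-\sqrt\delta\,|x|_\infty/32\bigr).
\]
This gives (i) with the stated rate. \qed

\section{Proof of the main results}

\subsection{Proof of Theorem~\ref{thm:1}}

After a dilation the hole is $K=D$, and the intensity is some $\nu>0$.
Cover $\Lambda_{3L}$ by at most $CL^n$ non-overlapping cubes $Q$ of side
$\ln L$. The probability that one of them contains no entire hole is at
most $CL^n\exp(-\nu(\ln L-2)^n)$, which tends to $0$ as $L\to\infty$.

Suppose that $u\in\Hs^1(Q)$ vanishes on a hole contained in $Q$, and let
$\bar u$ be its mean over $Q$. The Poincar\'e inequality gives
\[
 |D|\,|\bar u|^2\le\|u-\bar u\|_Q^2\le C(\ln L)^2\|\nabla u\|_Q^2 ,
\]
and hence $\|u\|_Q^2\le C_D(\ln L)^{n+2}\|\nabla u\|_Q^2$. Summing over
$Q$, we see that~\eqref{crit} holds for large $L$ with
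$E_0=\delta=(2C_D)^{-1}(\ln L)^{-n-2}$. \qed

\subsection{The corrector}

From now on we assume~\eqref{q} and take $\eps$ small. We write
$X\lesssim X'$ if $X\le CX'$ with $C$ depending only on $n$, $D$ and $q$.
\emph{With high probability} means with probability tending to $1$ as
$\eps\to0$. We set $\nu:=\eps^{-n}$, $d:=d\e$ and
\[
 \ell:=|\ln\eps|,\qquad
 \vartheta:=\begin{cases}\eps,&n=2,\\ \eps^{n/(n-2)},&n\ge3,\end{cases}
 \qquad\beta:=\ell^{-8},\qquad R:=\beta/\vartheta .
\]
Then
\begin{equation}\label{param}
 \delta\e=\ell^4R^{-2},\qquad\eps^n\le\vartheta,\qquad
 \eps^nR^{4-n}\le\beta,\qquad\eps^nR^{n-2}\le1 .
\end{equation}

Let $O:=\R^n$ for $n\ge3$ and $O:=B_{2R}$ for $n=2$. Let $H$ be the
capacitary potential of $D\e$ in $O$. It equals $1$ on $D\e$, is harmonic
in $O\setminus D\e$, and vanishes at infinity, respectively on $\partial O$.
Fix $\chi\in\mathsf C_0^\infty(B_1)$ with $0\le\chi\le1$ and $\chi=1$ on
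$B_{1/2}$. We define
\[
 w:=H\,\chi(\cdot/R),\qquad U:=\Delta w\ \text{ outside }D\e,\qquad
 U:=0\ \text{ on }D\e .
\]

\begin{lemma}\label{lem:w}
The function $w$ is Lipschitz, $0\le w\le1$, and in $B_R$
\[
 w(x)\lesssim\begin{cases}\eps^2\ln\dfrac{4R}{|x|+d},&n=2,\\[1.5ex]
 \eps^n(|x|+d)^{2-n},&n\ge3.\end{cases}
\]
With a suitable constant $C_0$,
\[
 2|\nabla w(x)|\le a(x):=C_0\,\eps^n(|x|+d)^{1-n}\one_{B_R}(x).
\]
The function $U$ is supported in $\{R/2\le|x|\le R\}$, and
\begin{equation}\label{U}
 |U|\lesssim\eps^nR^{-n},\qquad
 \Bigl|\nu\int U\dd x-q\e\Bigr|\lesssim\vartheta^2\ell .
\end{equation}
\end{lemma}

\begin{proof}
For some $r_0>0$ we have $B_{r_0d}\subset D\e\subset\overline{B_d}$. By the
maximum principle, $H$ lies between the explicit capacitary potentials of
these two balls. This gives the bound on $w$. It also shows that the
oscillation of $H$ is $\lesssim\eps^nr^{2-n}$ on
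$B_{2r}\setminus B_{r/2}$ for $2d\le r\le R$, and $\lesssim\eps^nd^{2-n}$
on $B_{4d}$. The interior and boundary gradient estimates for harmonic
functions now give the bounds on $\nabla w$ and $U$.

By Green's formula $\int U\dd x=\capty(D\e,O)$, as in~\cite{KP18}. For
$n\ge3$ this equals $\capty(D\e)$. For $n=2$, comparison with the same
balls gives $2\pi/\capty(D\e,B_\rho)=\ln(\rho/d)+\mathcal O(1)$ for
$\rho\ge1$. Hence $|\capty(D\e,O)-\capty(D\e)|\lesssim\eps^4\ell$.
\end{proof}

We record several integrals. Put $\Gamma(x):=|x|^{2-n}$ for $n\ge3$ and
$\Gamma(x):=1+|\ln|x||$ for $n=2$. The function $b:=\nu\,a*a$ vanishes
outside $B_{2R}$. In this ball $b\lesssim\eps^n(|x|+d)^{2-n}$ for $n\ge3$,
and $b\lesssim\eps^2\ln(8R/|x|)$ for $n=2$. Recall that a convolution of
two non-negative radially decreasing functions is maximal at $0$.
Integration in polar coordinates gives the following upper bounds, up to
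constants:
\[
\begin{array}{c|ccc}
 &n=2&n=3&n\ge4\\ \hline
 \nu\|w\|^2&\eps^2R^2&dR&d^2\ell\\
 \nu\|a*w\|_\infty&\eps^2R&d\ell&d\\
 \int\Gamma b^2\dd x&\eps^4R^2\ell&d^2\ell&d^2
\end{array}
\]
Hence, in all dimensions,
\begin{equation}\label{int1}
 \nu\|w\|^2\lesssim\beta,\qquad\nu\|a*w\|_\infty\lesssim\vartheta\ell,\qquad
 \int\Gamma b^2\dd x\lesssim\vartheta^2\ell .
\end{equation}
In the same way,
\begin{equation}\label{int2}
 \int a\dd x\lesssim\eps^nR\le\beta,\qquad\|a\|^2\lesssim\eps^n,\qquad
 \bigl\|(\Gamma\one_{B_{2\sqrt n}})*a^2\bigr\|_\infty\lesssim1 .
\end{equation}

We work on the torus $\T:=\R^n/S\Z^n$, where $S$ is an integer in
$[8R,9R]$, and write $|x|$ for the distance to $0$ in $\T$. The functions
$w,U,a,b$ are regarded as functions on $\T$. Now $\omega$ is a Poisson
process of intensity $\nu$ on $\T$, and $\T\e$ is the complement of the
holes. The \emph{corrector} is
\[
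 G(x):=e^{\nu\int w}\prod_{y\in\omega}\bigl(1-w(x-y)\bigr).
\]
It is Lipschitz and vanishes on all holes, however they overlap. Thus
$f\mapsto Gf$ maps smooth functions into $\Ho(\T\e)$. This map takes the
place of the identification operator $J^1\e$ of~\cite{KP18}.

For $h=w$ and for $h=v:=2w-w^2$ we set
\[
 T_h(x):=e^{\nu\int h}\sum_{\substack{y,y'\in\omega\\ y\ne y'}}
 \nabla h(x-y)\cdot\nabla h(x-y')
 \prod_{y''\in\omega\setminus\{y,y'\}}\bigl(1-h(x-y'')\bigr).
\]
In both cases $0\le h\le\min\{1,2w\}$ and $|\nabla h|\le a$. The product
rule gives
\begin{equation}\label{eqG}
 -\Delta G=VG-T_w\quad\text{in }\T\e,\qquad
 V(x):=\sum_{y\in\omega}\frac{U}{1-w}(x-y),
\end{equation}
where the quotient is $0$ outside the support of $U$. Since
$1-v=(1-w)^2$, we also have
\begin{equation}\label{GT}
 G\,T_w=\tfrac14e^{\nu\|w\|^2}\,T_v .
\end{equation}

\subsection{Estimates for $G$ and $V$}

For $z\in\Z^n/S\Z^n$ let $Q_z:=z+(-1,1)^n$.

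\begin{lemma}\label{lem:linear}
With high probability
\[
 0\le G\le2,\qquad\max_z\|G-1\|_{Q_z}\lesssim\ell^{-1},\qquad
 \|V-q\e\|_\infty\lesssim\ell^{-3}R^{-2}.
\]
\end{lemma}

\begin{proof}
Bernstein's inequality for Poisson sums states that, for bounded $h$ and
fixed $x$,
\begin{equation}\label{bern}
 \Bigl|\sum_{y\in\omega}h(x-y)-\nu\int h\Bigr|
 \le\ell\sqrt{2\nu}\,\|h\|+\ell^2\|h\|_\infty
\end{equation}
with probability at least $1-2e^{-\ell^2}$. Note that $e^{-\ell^2}$ is
smaller than any power of $\eps$. In particular, with high probability
each unit cube contains $\lesssim\nu$ points. If $|\nabla h|\lesssim1$,
the sum is then Lipschitz in $x$ with constant at most $\eps^{-C}$. We
apply~\eqref{bern} on a grid whose mesh is a large fixed power of $\eps$.
It follows that, with high probability, \eqref{bern} holds for all
$x\in\T$ with an additional error $\eps^{10}$.

First take $h=U/(1-w)$. On the support of $U$ one has
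$w\lesssim\eps^nR^{2-n}$. By~\eqref{U} and~\eqref{param},
\[
 |V-q\e|\lesssim\ell(\eps^nR^{-n})^{1/2}+\ell^2\eps^nR^{-n}
 +\eps^nR^{2-n}+\vartheta^2\ell\lesssim\ell^{-3}R^{-2}.
\]

Next, split $w=w_0+w_1$ with $w_0:=w\,\chi(\cdot/\eps)$. By
Lemma~\ref{lem:w}, both $\nu\int w_0$ and $\|w_1\|_\infty$ are
$\lesssim\eps^2\ell$. Take $h=-\ln(1-w_1)$. By~\eqref{int1},
$\nu\|h\|^2+\nu\int|h-w|\lesssim\beta$. So~\eqref{bern} gives, uniformly
in $x$,
\[
 e^{\nu\int w}\prod_{y\in\omega}\bigl(1-w_1(x-y)\bigr)=1+\mathcal O(\ell^{-3}).
\]
To obtain $G$ we multiply this by the factors $\frac{1-w}{1-w_1}(x-y)$,
which lie in $[0,1]$ and are at least $1-2w_0(x-y)$. Hence $G\le2$ and
\[
 |G(x)-1|^2\le|G(x)-1|\lesssim\ell^{-3}+\sum_{y\in\omega}w_0(x-y).
\]
The integral of the last sum over $Q_z$ is
$\lesssim\nu\int w_0\lesssim\eps^2\ell$.
\end{proof}

\subsection{Estimates for $T_w$ and $T_v$}

These functions are not small pointwise. They are small in weak norms
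because $\int\nabla h=0$. The three quantities in the next lemma
correspond to those in the moment inequalities for degenerate
$U$-statistics~\cite{GLZ00}. We put
\[
 s:=\vartheta\ell^4,\qquad\tilde b:=b+s^2,\qquad a_y:=a(\cdot-y).
\]

\begin{lemma}\label{lem:moment}
Let $h\in\{w,v\}$. Let $\kappa,\hat\kappa$ be real, integrable, symmetric,
positive semi-definite kernels on $\T\times\T$ with $|\kappa|\le\hat\kappa$.
Suppose that none of the numbers
\begin{align*}
 I_1&:=\iint\hat\kappa(x,x')\,\tilde b(x-x')^2\dd x\dd x',\\
 I_2&:=\sup_{y\in\T}\iint\hat\kappa(x,x')\,a_y(x)a_y(x')\,\tilde b(x-x')\dd x\dd x',\\
 I_3&:=\sup_{y\in\T}\iint\hat\kappa(x,x')\,a_y(x)^2a_y(x')^2\dd x\dd x'
\end{align*}
exceeds $M^2$, where $M>0$. Then, with probability at least
$1-e^{-\ell^2}$,
\[
 \Xi:=\iint\kappa(x,x')\,T_h(x)T_h(x')\dd x\dd x'\lesssim\ell^8M^2 .
\]
\end{lemma}

\begin{proof}
By homogeneity we may take $M=1$. Let $m:=\lceil\ell^2\rceil$ and $p:=2m$.
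Since $\Xi\ge0$, by Markov's inequality it suffices to show that
$\EE\,\Xi^m\le(Cm^4)^m$.

Fix $x_1,\dots,x_p\in\T$ and write $h_i(y):=h(x_i-y)$. In
$\prod_iT_h(x_i)$ we expand the $i$-th scalar product as a sum over a
coordinate $l_i\in\{1,\dots,n\}$. Each index $i$ carries two summation
variables in $\omega$, which we call its legs. We sort the terms by the
partition $\pi$ of the $2p$ legs into blocks of coinciding points. The two
legs of an index lie in different blocks. We write $i\in B$ if the block
$B$ contains a leg of $i$.

For bounded functions $\phi_1,\dots,\phi_k,\psi$, conditioning on the
number of points gives the following case of the Mecke formula:
\[
 \EE\sum_{\substack{y_1,\dots,y_k\in\omega\\ \text{distinct}}}
 \prod_j\phi_j(y_j)\prod_{y\in\omega\setminus\{y_1,\dots,y_k\}}\psi(y)
 =e^{\nu\int(\psi-1)}\prod_j\nu\int\phi_j .
\]
Hence the contribution of $(l_i)$ and $\pi$ to $\EE\prod_iT_h(x_i)$ equals
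\begin{equation}\label{mecke}
 \exp\Bigl(\nu\int\Bigl[\prod_i(1-h_i)-1+\sum_ih_i\Bigr]\Bigr)
 \prod_{B\in\pi}\nu\int\prod_{i\in B}(\partial_{l_i}h)(x_i-y)
 \prod_{i\notin B}(1-h_i(y))\dd y .
\end{equation}
The square bracket is at most $\sum_{i<j}h_ih_j$. So the exponential is at
most $\exp(Cp^2\beta)\le2$. The factor of a block with $|B|\ge2$ is bounded
in modulus by $\nu\int\prod_{i\in B}a_y(x_i)\dd y$. If $|B|=1$, we may
subtract $1$ from the product over $i\notin B$, because $\int\nabla h=0$.
By~\eqref{int1} the factor is then bounded by $2p\nu\|a*w\|_\infty\le s$.

To treat both cases together, we add a point $\star$ to $\T$ and put
$a_\star:\equiv s$ and $\mu:=\nu\dd y+\delta_\star$. Then
$\int a_y(x)a_y(x')\dd\mu(y)=\tilde b(x-x')$. For
$y,y'\in\T\cup\{\star\}$ let
\[
 \K(y,y'):=\Bigl(\iint\hat\kappa(x,x')\,(a_ya_{y'})(x)\,(a_ya_{y'})(x')
 \dd x\dd x'\Bigr)^{1/2}.
\]
This symmetric kernel satisfies
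\begin{equation}\label{K}
 \iint\K^2\dd\mu\dd\mu\le1,\qquad\sup_y\int\K(y,\cdot)^2\dd\mu\le1,\qquad
 \sup\K\le1 .
\end{equation}
Indeed, the first integral is $I_1$. For points of $\T$ the second bound
follows from $I_2\le1$, and the third from $I_3\le1$ and the
Cauchy--Schwarz inequality. If one of the points is $\star$, each bound
follows from the preceding one, since $\mu(\{\star\})=1$.

We multiply~\eqref{mecke} by $\prod_{j=1}^m\kappa(x_{2j-1},x_{2j})$ and
integrate over all $x_i$. By the Cauchy--Schwarz inequality for the form
with kernel $\hat\kappa$, the result is bounded in modulus by
\begin{equation}\label{graph}
 2\int\prod_{i=1}^p\K(y_{B_i},y_{B_i'})\prod_{B\in\pi}\dd\mu_B(y_B).
\end{equation}
Here $B_i\ne B_i'$ are the blocks containing the legs of $i$, and
$\mu_B:=\delta_\star$ if $|B|=1$, $\mu_B:=\nu\dd y$ otherwise.

The variable $y_B$ occurs in exactly $|B|$ factors. We integrate the
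variables in order of increasing $|B|$, each time applying H\"older's
inequality with all exponents equal to $|B|$. For $|B|=1$ we bound the
value at $\star$ by the norm in $\Lt(\mu)$. In the end each factor is
replaced by a mixed norm
\[
 \Bigl(\int\Bigl(\int\K(y,y')^{r}\dd\mu(y)\Bigr)^{r'/r}\dd\mu(y')\Bigr)^{1/r'},
 \qquad 2\le r\le r' .
\]
By~\eqref{K} the inner integral is at most $\int\K(y,y')^2\dd\mu(y)\le1$.
Hence the mixed norm is at most $(\iint\K^2\dd\mu\dd\mu)^{1/r'}\le1$, and
\eqref{graph} is at most $2$. There are at most $n^p(2p)^{2p}$ choices of
$(l_i)$ and $\pi$. Therefore $\EE\,\Xi^m\le(Cm^4)^m$.
\end{proof}

Let $\Pi$ be the orthogonal projection in $\Lt(\T)$ onto the Fourier modes
$e^{i\xi\cdot x}$ with $|\xi|\le\xi_0:=2\sqrt{q+1}$. On its range each
derivative is a bounded operator, uniformly in $\eps$. We use the norm
\[
 \|f\|_*^2:=\|\nabla f\|^2+R^{-2}\|f\|^2 .
\]

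\begin{lemma}\label{lem:T}
With high probability, for all real $f=\Pi f$ and $g\in\Hs^1(\T)$,
\begin{align}
 \Bigl|\int GT_w\,f^2\dd x\Bigr|&\lesssim\ell^{-3}\|f\|_*^2,\label{T1}\\
 \Bigl|\int T_w\,fg\dd x\Bigr|&\lesssim\ell^{-3}\|f\|_*\|g\|_{\Hs^1}.\label{T2}
\end{align}
\end{lemma}

\begin{proof}
\emph{Proof of \eqref{T1}.} Fix an even real function
$\theta\in\mathsf C_0^\infty(\R^n)$ equal to $1$ for $|\xi|\le2\xi_0$. For
$l=1,\dots,n$ let $k_l$ be the convolution kernel on $\T$ with multiplier
$-i\xi_l|\xi|^{-2}\theta(\xi)$ for $\xi\ne0$, and $0$ for $\xi=0$. Put
$k_0:\equiv RS^{-n}$. Then
\begin{equation}\label{rep}
 f^2=R^{-1}k_0*f^2+\sum_{l=1}^nk_l*\partial_l(f^2).
\end{equation}
By scaling from the unit torus, the gradient of the periodic Green
function is $\mathcal O(|x|^{1-n})$ uniformly in $S$. The kernels
$k_1,\dots,k_n$ arise from it by convolution with a fixed Schwartz
function. Hence $|k_l(x)|\lesssim(1+|x|)^{1-n}$ for $l=0,\dots,n$. It
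follows that $\int|k_l|\lesssim R$ and $|k_l|*|k_l|\lesssim\ell\,\Gamma$.

We apply Lemma~\ref{lem:moment} with $h=v$,
$\kappa(x,x')=k_l(x_0-x)k_l(x_0-x')$ and $\hat\kappa=|\kappa|$. On the
support of $b$ one has $\Gamma\gtrsim R^{2-n}$.
Using~\eqref{param}, \eqref{int1} and~\eqref{int2}, we find
\begin{align*}
 I_1&\lesssim\ell\int\Gamma b^2+s^4R^2\lesssim\vartheta^2\ell^2,\\
 I_2&\lesssim\nu^{-1}\int b^2+s^2\Bigl(\int a\Bigr)^2
 \lesssim\eps^nR^{n-2}\vartheta^2\ell+s^2\beta^2\lesssim\vartheta^2\ell,\\
 I_3&\lesssim\|a\|^4\lesssim\vartheta^2 .
\end{align*}
Thus $|(k_l*T_v)(x_0)|\lesssim\vartheta\ell^5=\ell^{-3}R^{-1}$ with
probability at least $1-e^{-\ell^2}$. The function $F=k_l*T_v$ has
frequencies in a fixed ball, so $\|\nabla F\|_\infty\lesssim\|F\|_\infty$.
Therefore $\|F\|_\infty$ is at most twice the maximum of $|F|$ on a grid
of fixed small mesh. A union bound and~\eqref{GT} show that, with high
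probability, $\|k_l*(GT_w)\|_\infty\lesssim\ell^{-3}R^{-1}$ for all $l$.
Each $k_l$ is even or odd, so~\eqref{rep} gives
\[
 \Bigl|\int GT_w\,f^2\dd x\Bigr|\lesssim
 \ell^{-3}R^{-1}\bigl(R^{-1}\|f\|^2+\|f\|\,\|\nabla f\|\bigr)
 \lesssim\ell^{-3}\|f\|_*^2 .
\]

\emph{Proof of \eqref{T2}.} Let $\zeta_z\ge0$ be the translates of a fixed
smooth function, supported in $Q_z$, with $\sum_z\zeta_z^2=1$. We identify
$Q_z$ with a cube in $\R^n$ and put $Z_z:=\|\zeta_zT_w\|_{\Hs^{-1}(\R^n)}$.
Let $\mathcal Y$ be the kernel of $(1-\Delta)^{-1}$ in $\R^n$, so that
$0\le\mathcal Y\lesssim\Gamma$. For a lattice point $z_0$ we apply
Lemma~\ref{lem:moment} with $h=w$ and
\[
 \kappa(x,x')=\hat\kappa(x,x')=\sum_z(1+|z-z_0|)^{2-n}\,
 \zeta_z(x)\,\mathcal Y(x-x')\,\zeta_z(x').
\]
The weights sum to $\mathcal O(R^2)$, and
$\kappa(x,x')\lesssim(\Gamma\one_{B_{2\sqrt n}})(x-x')$.
By~\eqref{int1} and~\eqref{int2},
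\[
 I_1\lesssim R^2\!\int_{B_{2\sqrt n}}\!\Gamma\tilde b^2\lesssim\beta^2\ell,\qquad
 I_2\lesssim\nu^{-1}\!\int_{B_{2\sqrt n}}\!\Gamma b\tilde b\lesssim\vartheta^2\ell,\qquad
 I_3\lesssim\|a\|^2\lesssim\eps^n .
\]
So we may take $M^2=C\beta^2\ell$. By a union bound, with high probability
\begin{equation}\label{kato}
 \max_{z_0}\sum_z(1+|z-z_0|)^{2-n}Z_z^2\lesssim\ell^{-7}.
\end{equation}

Let $W:=\sum_zZ_z^2\one_{Q_z}$ and $\mathcal G:=(-\Delta+R^{-2})^{-1}$ on
$\T$. The kernel of $\mathcal G$ is positive, and
$(\mathcal G\one_{Q_z})(x)\lesssim\ell(1+|x-z|)^{2-n}$, because $S$ is
comparable to $R$. By the Schur test and~\eqref{kato},
$\|W^{1/2}\mathcal GW^{1/2}\|\le\|\mathcal G(W)\|_\infty\lesssim\ell^{-6}$.
In other words, $\int Wf^2\lesssim\ell^{-6}\|f\|_*^2$. The Sobolev
embedding gives
$\|f\|_{\mathsf C^1(Q_z)}^2\lesssim\|f\|_{Q_z}^2+\|\nabla f\|^2_{\Hs^n(Q_z)}$.
Since $f=\Pi f$, we obtain
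\[
 \sum_zZ_z^2\|f\|^2_{\mathsf C^1(Q_z)}
 \lesssim\int Wf^2\dd x+\max_zZ_z^2\,\|\nabla f\|^2\lesssim\ell^{-6}\|f\|_*^2 .
\]
Finally,
\[
 \Bigl|\int T_wfg\dd x\Bigr|\le\sum_zZ_z\|\zeta_zfg\|_{\Hs^1}
 \lesssim\sum_zZ_z\|f\|_{\mathsf C^1(Q_z)}\|g\|_{\Hs^1(Q_z)},
\]
and~\eqref{T2} follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The form estimate}

For real $u,u'\in\Ho(\T\e)$ we introduce the shifted form
\[
 \form\e[u,u']:=\int_\T(\nabla u\cdot\nabla u'-q\e uu')\dd x,\qquad
 \form\e[u]:=\form\e[u,u].
\]

\begin{lemma}\label{lem:form}
With high probability every real $u\in\Ho(\T\e)$ can be written as
$u=Gf+g$, where $f=\Pi f$, $\|f\|\le2\|u\|$, $g\in\Ho(\T\e)$, $\Pi g=0$, and
\begin{equation}\label{form}
 \bigl|\form\e[u]-\|\nabla f\|^2-\form\e[g]\bigr|
 \lesssim\ell^{-1}\bigl(\|f\|_*^2+\|\nabla g\|^2\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Assume the conclusions of Lemmas~\ref{lem:linear} and~\ref{lem:T}. For
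$F=\Pi F$ the Sobolev embedding gives
\begin{equation}\label{mult}
 \|(G-1)F\|^2\le\sum_z\|G-1\|_{Q_z}^2\sup_{Q_z}|F|^2\lesssim\ell^{-2}\|F\|^2 .
\end{equation}
Hence $\Pi G\Pi$ is invertible on the range of $\Pi$, with inverse of norm
at most $2$. We put $f:=(\Pi G\Pi)^{-1}\Pi u$ and $g:=u-Gf$. Both functions
are real, $g\in\Ho(\T\e)$ and $\Pi g=0$. In particular,
\begin{equation}\label{high}
 \int\nabla f\cdot\nabla g\dd x=0,\qquad4(q+1)\|g\|^2\le\|\nabla g\|^2 .
\end{equation}

The right-hand side of the equation in~\eqref{eqG} is bounded, so this
equation may be tested with any function from $\Ho(\T\e)$. Testing with
$Gf^2$ gives
\[
 \form\e[Gf]=\|G\nabla f\|^2+\int(V-q\e)G^2f^2\dd x-\int GT_w\,f^2\dd x .
\]
By~\eqref{mult}, Lemma~\ref{lem:linear} and~\eqref{T1},
\begin{equation}\label{diag}
 \bigl|\form\e[Gf]-\|\nabla f\|^2\bigr|\lesssim\ell^{-1}\|f\|_*^2 .
\end{equation}
Testing with $fg$ gives
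\[
 \form\e[Gf,g]=\int\nabla f\cdot(G\nabla g-g\nabla G)\dd x
 +\int(V-q\e)Gfg\dd x-\int T_wfg\dd x .
\]
In the first integral we write $\nabla G=\nabla(G-1)$ and integrate by
parts over $\T$. In view of~\eqref{high} it becomes
\[
 \int(G-1)\bigl(2\nabla f\cdot\nabla g+g\Delta f\bigr)\dd x .
\]
We apply~\eqref{mult} to $\nabla f$ and to $\Delta f$, and use
$\|\Delta f\|\le\xi_0\|\nabla f\|$. Together with Lemma~\ref{lem:linear},
\eqref{T2} and~\eqref{high}, this yields
\begin{equation}\label{offdiag}
 |\form\e[Gf,g]|\lesssim\ell^{-1}\|f\|_*\|\nabla g\| .
\end{equation}
Since $\form\e[u]=\form\e[Gf]+2\form\e[Gf,g]+\form\e[g]$, the
estimates~\eqref{diag} and~\eqref{offdiag} prove~\eqref{form}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:2}}

For small $\eps$ we have $q\e\le q+1$, so~\eqref{high} gives
$\form\e[g]\ge\frac34\|\nabla g\|^2$. The gradient terms on the right-hand
side of~\eqref{form} can therefore be absorbed. With high probability we
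obtain
\[
 \form\e[u]\ge-C\ell^{-1}R^{-2}\|f\|^2\ge-R^{-2}\|u\|^2
 \qquad\text{for all real }u\in\Ho(\T\e).
\]
The cube $\Lambda_{3R+1}$ embeds in $\T$, and it contains the centers of
all holes meeting $\Lambda_{3R}$. Hence $\T\e\cap\Lambda_{3R}$ has the same
law as $\Omega\e\cap\Lambda_{3R}$, and
\[
 \PP\bigl(\lambda(\Lambda_{3R})<q\e-R^{-2}\bigr)\to0\qquad\text{as }\eps\to0 .
\]

Let $0<E_0\le q\e-\delta\e$. We apply Theorem~\ref{thm:crit} with
\[
 K=D\e,\qquad E_1=q+1,\qquad L=R,\qquad\delta=q\e-R^{-2}-E_0 .
\]
The second condition in~\eqref{crit} has just been verified.
By~\eqref{param}, $\delta\ge\frac12(q\e-E_0)\ge\frac12\ell^4R^{-2}$. Thus
$\sqrt\delta\,L\ge\ell^2/2$, whereas $\ln(2+\nu+L)\lesssim\ell$. So the
first condition also holds for small $\eps$, uniformly in $E_0$. We
conclude that $\A\e$ is localized in $[0,E_0)$ with rate
\[
 \tfrac1{40}\sqrt{\delta/n}\ge\tfrac1{60}\sqrt{(q\e-E_0)/n}.
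\]
This completes the proof. \qed

\end{document}
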